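\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frB}{\mathfrak{B}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\sfe}{\mathsf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\bulk}{\phi_{\rm bulk}}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step}~#1}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The wetting transition of the Potts model]{Pinning versus entropic repulsion at the threshold: the wetting transition of the planar Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

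\begin{abstract}
An interface of the two-dimensional Potts model that runs along a wall with weakened couplings gains energy by touching the wall and loses entropy by staying close to it. We prove that the resulting wetting transition is of second order, for every number of colours and at every temperature below the critical one: the free energy gained by the interface vanishes quadratically at the threshold. We also determine, up to constants and uniformly across the critical window, the partition function of the interface and its mean number of contacts with the wall. The proof uses neither integrability nor a small parameter. It also gives the order of the pinning transition on a line of defects, for all subcritical random-cluster models with $q\ge1$ in dimensions $d\ge4$, as conjectured by Ott and Velenik.
\end{abstract}

\maketitle

\section{Introduction}

Take the $q$-state Potts model on the upper half-plane at an inverse temperature $\beta>\beta_c$. Impose one colour on a segment of the bottom wall and another colour on the rest of the boundary, so that an interface joins the two ends of the segment. If the coupling $h$ between the wall and the first row of spins is smaller than $\beta$, the interface saves energy wherever it lies on the wall. It also pays for lying there, because the wall suppresses its fluctuations. The value $h_w$ at which the two effects balance is the wetting threshold. For $q=2$, Abraham \cite{Ab} computed $h_w$ and found that the free energy gained by the interface vanishes as $(h_w-h)^2$. The same behaviour is expected for $q\geq 3$, where no exact solution is available.

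The expectation comes from a simpler problem \cite{Fi,Gi}. Replace the interface by a non-negative random walk which collects a factor $\lambda$ at each return to zero. The returns form a renewal sequence with inter-arrival weights $K(n)\asymp n^{-3/2}$, and the partition functions have the generating function $\chi(\lambda,s)=(1-\lambda\sum_nK(n)e^{-sn})^{-1}$. Hence
\begin{equation}\label{eq:toy}
\partial_\lambda\chi\asymp\chi^2\qquad\text{and}\qquad-\partial_s\chi\asymp\chi^2s^{-1/2}.
\end{equation}
The free energy is the value of $s$ at which $1/\chi$ vanishes, and \eqref{eq:toy} forces it to be quadratic in $\lambda-\lambda_c$.

The contacts of a true interface do not form a renewal sequence. The interface has overhangs, its distant parts interact, and it feels the wall at every distance. Ioffe, Shlosman and Toninelli \cite{IST} found a way to handle these effects for low temperature Ising polymers. They cut the contour into irreducible animals, expand the interaction with the wall as a product of factors $1+(e^{\varphi}-1)$ over the animals, and bound the stretches between the selected animals by quantities of the unperturbed model. Entropic repulsion makes the resulting recursion contract, so a weak attraction does not pin the contour.

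Our main result (Theorem~\ref{thm:Potts}) is that the Potts interface has the critical behaviour of the random walk model, for all $q\ge2$ and all $\beta>\beta_c$. The difficulty is that the threshold is not explicit and is not close to any model that one understands. At $h_w$ the attraction is exactly as strong as the repulsion, so an expansion around the homogeneous half-plane which loses constant factors cannot reach it.

We therefore run the expansion of \cite{IST} around an \emph{arbitrary} strength of the wall. The stretches between the selected animals are bounded by the unknown generating function $\chi$ itself, instead of by random walk estimates. This gives one of the four inequalities in \eqref{eq:toy}. The other three come from cutting and gluing the same animals. Constant factors are now harmless, since they affect only the derivatives of $1/\chi$. In place of an exact factorization of weights we use two opposite consequences of the FKG inequality: clusters of prescribed shapes attract each other, whereas increasing events realized by distinct clusters repel each other. Finally, the factor $s^{-1/2}$ is not computed from a random walk. We show that it is the same for the wall and for an unmodified line in the full plane, and then read it off from the bulk Ornstein--Zernike asymptotics.

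\section{The Main Result}

\subsection{The Potts model near a wall}
Fix an integer $q\ge2$, an inverse temperature $\beta>\beta_c=\log(1+\sqrt q)$ and $h\in(0,\beta]$. Let $\Lambda_N=\{-N+1,\dots,N\}\times\{1,\dots,N\}$. For $0\le n<N$ set
\[
\calZ_{N,n}=\sum_{\sigma\in\{1,\dots,q\}^{\Lambda_N}}\exp\Big(\sum_{\{x,y\}}J_{xy}\one_{\{\sigma_x=\sigma_y\}}\Big).
\]
The inner sum is over nearest neighbour pairs that meet $\Lambda_N$. We take $J_{xy}=h$ for the pairs $\{(i,0),(i,1)\}$ and $J_{xy}=\beta$ for all others. Outside $\Lambda_N$ the spins equal $2$ at $(1,0),\dots,(n,0)$ and $1$ elsewhere. The partition function and the free energy of the interface are
\[
R_n(h)=\lim_{N\to\infty}\frac{\calZ_{N,n}}{\calZ_{N,0}},\qquad
\tau_\beta(h)=-\lim_{n\to\infty}\frac1n\log R_n(h).
\]
Both limits exist, and $\tau_\beta:=\tau_\beta(\beta)$ is the bulk surface tension in the horizontal direction (see Section~\ref{sec:Ref}). By the \emph{interface} we mean the dual cluster which joins the two ends of the segment in the Edwards--Sokal coupling, in the limit $N\to\infty$. Let $\calN_n(h)$ be the expected number of its vertices at height $1/2$.

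\begin{theorem}\label{thm:Potts}
Let $q\ge2$ and $\beta>\beta_c$. There exist $0<h_1<h_w<\beta$ such that the following holds uniformly in $h$ and $n\ge1$, with $\Delta=|h-h_w|+n^{-1/2}$.
\begin{enumerate}
\item[(i)] If $h\in[h_w,\beta]$, then $\tau_\beta(h)=\tau_\beta$, and
\[
R_n(h)\asymp n^{-3/2}\Delta^{-2}e^{-n\tau_\beta},\qquad \calN_n(h)\asymp\Delta^{-1}.
\]
\item[(ii)] If $h\in[h_1,h_w]$, then
\[
\tau_\beta-\tau_\beta(h)\asymp(h_w-h)^2,\qquad R_n(h)\asymp\Delta\, e^{-n\tau_\beta(h)},\qquad\calN_n(h)\asymp n\Delta .
\]
\end{enumerate}
\end{theorem}

In particular, at the threshold the prefactor is of order $n^{-1/2}$ and there are of order $\sqrt n$ contacts. The critical window has width $n^{-1/2}$, and the density of contacts vanishes linearly as $h\uparrow h_w$.

\subsection{The random-cluster model with a modified line}
Let $d\ge2$ and let $q\ge1$ be real. Given parameters $p_e\in[0,1)$ on the edges of $\bbZ^d$, the free random-cluster measure is the increasing limit, along finite boxes, of the measures with weights
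\[
q^{\#\text{clusters}}\prod_ep_e^{\omega_e}(1-p_e)^{1-\omega_e}.
\]
We use its standard properties \cite[Chapters 3 and 4]{Gr}. It satisfies the FKG inequality and is stochastically increasing in each $p_e$. Its connection probabilities are the limits of the finite volume ones. Given the other edges, $e$ is open with probability between $p_e/(p_e+q(1-p_e))$ and $p_e$.

Fix $0<p<p_c(q,d)$, let $\bulk$ be the measure with $p_e\equiv p$, and put
\[
\tau=-\lim_{n\to\infty}\frac1n\log\bulk(0\lra n\sfe_1)>0 .
\]
Write points as $x=(x_1,r)$ with $r\in\bbZ^{d-1}$, and let $\calL=\{r=0\}$. We consider a graph $\bbG$ in one of the following geometries:
\begin{itemize}
\item[(W)] $d=2$ and $\bbG=\bbH:=\bbZ\times\{0,1,2,\dots\}$, so that $\calL$ is a wall;
\item[(D$_d$)] $\bbG=\bbZ^d$, so that $\calL$ is a line of defects.
\end{itemize}
For $u\in[p,1)$, let $\phi_u$ be the free measure with $p_e=u$ on the edges of $\calL$, $p_e=p$ on the other edges of $\bbG$, and $p_e=0$ outside $\bbG$. Put $G_u(x,y)=\phi_u(x\lra y)$ and $G_u(n)=G_u(0,n\sfe_1)$. By FKG the limit $\tau(u)=-\lim_n\frac1n\log G_u(n)$ exists, and $G_u(n)\le e^{-\tau(u)n}$. Define
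\[
f(u)=\tau-\tau(u),\qquad u_c=\sup\{u\geq p:\ f(u)=0\}.
\]
The function $f$ is non-decreasing, and $f(p)=0$ by Lemma~\ref{lem:crude} below.

\begin{theorem}\label{thm:FK}
Let $q\ge1$ and $0<p<p_c(q,d)$. In the geometries {\rm(W)} and {\rm(D$_d$)}, $d\ge4$, we have $p<u_c<1$, and for all sufficiently small $\delta>0$,
\[
f(u_c+\delta)\asymp
\begin{cases}
\delta^2&\text{in {\rm(W)} and {\rm(D$_4$)}},\\
\delta/\log(1/\delta)&\text{in {\rm(D$_5$)}},\\
\delta&\text{in {\rm(D$_d$)}, } d\ge6.
\end{cases}
\]
\end{theorem}

\subsection{Examples, applications and perspectives}
For the Ising model, the phase diagram of wetting and its interpretation in terms of interfaces were developed in \cite{Ab,FP,PV}. Theorem~\ref{thm:Potts} recovers Abraham's exponent without the exact solution. Beyond $q=2$, the closest results we know lie on the delocalized side of the transition: the absence of pinning for low temperature polymers \cite{IST}, and the convergence of the Potts interface to a Brownian excursion for $h=\beta>\beta_c$ \cite{IOVW}. Dober, Glazman and Ott \cite{DGO} recently described a different wetting phenomenon, that of an interface between two ordered phases by the disordered phase, at $\beta=\beta_c$ and for $q>4$. To our knowledge the order of the transition at a wall was not known for any $q\ge3$, even at low temperature.

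In the geometry (D$_d$), the case $q=1$ is Bernoulli percolation with a line of defects, studied by Friedli, Ioffe and Velenik \cite{FIV}. For integer $q\ge2$, $\tau(u)$ is the longitudinal inverse correlation length of a high temperature Potts model with a defect line, studied by Ott and Velenik \cite{OV}. These papers show that $u_c=p$ for $d=2,3$, and they find the order of the transition there by comparison with the homogeneous model. For $d\ge4$ they show that $u_c>p$. They leave open the critical behaviour for $d\geq4$, as well as the case of a defect on the boundary. The three behaviours in Theorem~\ref{thm:FK} are those conjectured in \cite{OV}. In particular, pinning on a line is of first order exactly when $d\ge6$.

Besides the expansion of \cite{IST}, we borrow several ideas. Decompositions at break points and mass gap estimates belong to the Ornstein--Zernike theory \cite{CC,CIV}. Pivotal edges on the defect line are used for lower bounds in \cite{FIV,OV}. The passage from two-sided inequalities $\partial\chi\asymp\chi^2$ to critical exponents follows Aizenman and Newman \cite{AN}.

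All our estimates hold up to multiplicative constants. We do not prove that $f(u_c+\delta)/\delta^2$ converges, and we do not identify the scaling limit of the interface at $h_w$, which should be a reflected Brownian bridge.

\subsection{Organization of the paper}\mbox{}

\noindent{\bf Section~\ref{sec:Ref}.} Duality turns the Potts problem into the geometry (W). We express connection probabilities through weights of animals, state the bulk results that we use, and derive crude bounds valid up to and slightly beyond $u_c$.

\noindent{\bf Section~\ref{sec:Irr}.} We introduce the irreducible decomposition and state its mass gap (Proposition~\ref{prop:gap}). Two consequences are derived, one for cutting animals and one for gluing them.

\noindent{\bf Section~\ref{sec:Eff}.} Theorem~\ref{thm:ABC} is the counterpart of \eqref{eq:toy}. We show how it implies Theorems~\ref{thm:FK} and~\ref{thm:Potts}.

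\noindent{\bf Sections~\ref{sec:ABC} and~\ref{sec:gap}} contain the proofs of Theorem~\ref{thm:ABC} and of Proposition~\ref{prop:gap}.

\smallskip
\noindent{\bf Notation for constants and norms.} Constants $c,C,A$ are positive and finite, may change from line to line, and depend only on $d,q,p$ unless a subscript says otherwise. We write $a\asymp b$ for $cb\le a\le Cb$. Distances are taken in the $\ell^1$-norm. For a graph $D$, $|D|$ is its number of vertices, and $\sfC_x$ is the open cluster of $x$.

\section{Reformulation of the Main Result}\label{sec:Ref}

\subsection{Duality}
In the random-cluster representation, $\calZ_{N,n}/\calZ_{N,0}$ is the probability, under the wired measure, that no open path through $\Lambda_N$ joins the segment to the rest of the boundary. By planar duality \cite[Chapter 6]{Gr}, this is the probability that $(\frac12,\frac12)$ and $(n+\frac12,\frac12)$ are connected under the free measure on the dual rectangle. The edge dual to $\{x,y\}$ has parameter $q/(e^{J_{xy}}+q-1)$. Thus, in the geometry (W),
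\begin{equation}\label{eq:dual}
R_n(h)=G_u(n),\qquad p=\frac q{e^\beta+q-1},\qquad u=\frac q{e^h+q-1},
\end{equation}
and the interface has the law of $\sfC_0$ under $\phi_u(\,\cdot\,|\,0\lra n\sfe_1)$. The condition $\beta>\beta_c$ reads $p<\sqrt q/(1+\sqrt q)=p_c(q,2)$, see \cite{BDC}.

From now on we work in one of the geometries (W), (D$_2$), or (D$_d$) with $d\ge4$. The case (D$_2$) is auxiliary. Each geometry has a \emph{reference measure} $\phi^\circ$. In (W) and in (D$_2$) it is the homogeneous measure on $\bbH$, that is, the measure $\phi_p$ of (W). In (D$_d$), $d\geq 4$, it is $\bulk$. In all cases the parameters of $\phi_u$ are at least those of $\phi^\circ$. A superscript $\circ$ indicates quantities computed with $\phi^\circ$.

Since $G_u(n)\ge(u/(u+q(1-u)))^n$, we have $u_c<1$. We fix $\bar u\in(u_c,1)$ and consider only $u\le\bar u$.

\subsection{Representation of interfaces in terms of animals}
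An \emph{animal} is a finite connected subgraph of $\bbG$. For a finite subgraph $D$ with $k(D)$ components, let $\bar D$ be the set of all edges with an endpoint in $D$. Let $\phi[D]$ be the probability that the edges of $D$ are open and the other edges of $\bar D$ are closed. For an animal, this is the probability that it is an open cluster. For any free measure $\phi$, comparing weights in finite volume gives
\begin{equation}\label{eq:weight}
\phi[D]=q^{k(D)-|D|}\prod_{e\in D}\frac{p_e}{1-p_e}\cdot\phi(\bar D\text{ is closed}).
\end{equation}
For a family $\calA$ of animals, let $\calA^\uparrow$ be the event that some member of $\calA$ has all its edges open. Disjoint subgraphs always means vertex-disjoint.

\begin{lemma}\label{lem:weights}
Let $\phi$ be a free random-cluster measure.
\begin{enumerate}
\item[(i)] {\rm(Attraction)} If $D$ and $D'$ are disjoint, then $\phi[D\cup D']\ge\phi[D]\,\phi[D']$.
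\item[(ii)] {\rm(Repulsion)} Let $\calA_i$ be a family of animals containing a vertex $x^{(i)}$, for $1\le i\le m$. For every $D$, possibly empty,
\[
\sum\phi[D\cup\Gamma_1\cup\dots\cup\Gamma_m]\le\phi[D]\prod_i\phi(\calA_i^\uparrow),
\]
where the sum is over $\Gamma_i\in\calA_i$ disjoint from $D$ and from each other.
\item[(iii)] {\rm(Monotonicity)} If $\phi'$ has parameters $p'_e\ge p_e$, and $p_e>0$ on $D$, then
\[
\phi'[D]\le\phi[D]\prod_{e\in D}\frac{p_e'(1-p_e)}{p_e(1-p'_e)} .
\]
\item[(iv)] {\rm(Finite energy)} If $D,D'\subset\bbG$ differ by at most $j$ edges and vertices, then $\phi_u[D']\le A^j\phi_u[D]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The last factor in \eqref{eq:weight} is the probability of a decreasing event. So (i) follows from FKG, and (iii) from monotonicity in the parameters. For (iv), change one edge or one isolated vertex at a time in \eqref{eq:weight}. For (ii), condition on the event that defines $\phi[D]$. The edges outside $\bar D$ then follow the free measure with the parameters on $\bar D$ set to zero, which is dominated by $\phi$. This proves the case $m=1$, and the general case follows by summing over $\Gamma_m,\dots,\Gamma_1$ in turn.
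\end{proof}

Two instances of (iii) will be used repeatedly. For $u<u'$,
\begin{equation}\label{eq:lambda}
\phi_{u'}[\Gamma]\le\lambda^{|\Gamma\cap\calL|}\phi_u[\Gamma],\qquad\lambda=\lambda(u,u')=\frac{u'(1-u)}{u(1-u')} .
\end{equation}
Also, $\phi_u[\Gamma]\le\phi^\circ[\Gamma]$ if $\Gamma$ lies in the graph of $\phi^\circ$ and avoids $\calL$.

\subsection{Input from the bulk theory and crude bounds}
We use two published results. The first is from \cite{Hu}. The second is \cite[Theorem A]{CIV}, whose hypothesis of exponential decay was established for all $p<p_c$ in \cite{DRT}.

\begin{theorem}\label{thm:bulk}
Let $d\geq2$, $q\ge1$ and $0<p<p_c(q,d)$.
\begin{enumerate}
\item[(a)] $\bulk(|\sfC_0|\ge N)\le Ce^{-cN}$.
\item[(b)] There is a norm $\xi$ on $\bbR^d$, analytic away from the origin, such that $\bulk(0\lra x)\asymp|x|^{-(d-1)/2}e^{-\xi(x)}$ for $x\ne0$.
\end{enumerate}
\end{theorem}

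Here $\xi(\sfe_1)=\tau$. By FKG, convexity and the lattice symmetries,
\[
\bulk(0\lra x)\le e^{-\xi(x)}\le e^{-\tau|x_1|}.
\]
By differentiability and symmetry, $\xi(M\sfe_1+\sfe_j)-M\tau\to0$ as $M\to\infty$, for $j\ge2$. Put
\[
Z_u(n;r,r')=e^{\tau n}G_u\big((0,r),(n,r')\big),\qquad Z_u(n)=Z_u(n;0,0)\le e^{f(u)n}.
\]

\begin{lemma}\label{lem:crude}
We have $f(p)=f(u_c)=0$, and $f(u)\to0$ as $u\downarrow u_c$. There exist $c_0>0$ and $u_1\in(u_c,\bar u]$ such that the following holds for $u\in[p,u_1]$.
\begin{enumerate}
\item[(a)] $\phi_u(|\sfC_x|\ge N)\le Ce^{-c_0N}$ for all $x$ and $N$.
\item[(b)] For every $\epsilon>0$ there are integers $0\le\ell(r)\le M_\epsilon|r|$ such that, for all $n\ge0$ and all $r,r'$,
\[
Z_u(n;r,r')\le C_\epsilon e^{\epsilon(|r|+|r'|)}Z_u\big(n+\ell(r)+\ell(r')\big).
\]
\item[(c)] For every $\epsilon>0$ there is $u(\epsilon)>u_c$ such that, if $u\le u(\epsilon)$, then for all $x$ and $w\ge0$,
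\[
\phi_u\big(\exists\, y\in\sfC_x:\ |y_1-x_1|=w\big)\le C_\epsilon e^{-(\tau-\epsilon)w}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (b). Choose $M$ with $\xi(M\sfe_1+\sfe_j)\le M\tau+\epsilon/2$. Take $k$, and then $R$, so large that under the free measure with parameter $p$ on $[-R,R]^d$ the origin is connected to $k(M\sfe_1\pm\sfe_j)$ with probability at least $e^{-k(M\tau+\epsilon)}$. Given $r$, chain $m=\sum_j\lfloor|r_j|/k\rfloor$ translates of such connections, and put $\ell(r)=kMm$. In the geometry (W), start the chain at height $R$, so that all the boxes lie in $\bbH$. A bounded number of edges joins the two ends of the chain to $0$ and to $(\ell(r),r)$. By FKG,
\[
G_u\big(0,(\ell(r),r)\big)\ge c_\epsilon e^{-\tau\ell(r)-\epsilon|r|}.
\]
Attach such a connection to the left end of a connection from $(0,r)$ to $(n,r')$, and a mirror image to its right end. FKG then gives (b). Chaining connections from $0$ to $k\sfe_1$ in the same way gives $\tau(p)\le\tau$. The reverse inequality holds because $\bulk$ dominates $\phi_p$. So $f(p)=0$.

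Next we prove (a) for all $u\le\bar u$ with $f(u)\le\tau/2$. Work in a finite box, and consider animals containing $x$ with exactly $N$ vertices. By \eqref{eq:lambda} and Theorem~\ref{thm:bulk}(a), those with at most $\eta N$ vertices on $\calL$ have total weight at most $C\lambda(p,\bar u)^{\eta N}e^{-cN}$. This is exponentially small if $\eta$ is small. Each remaining animal contains two vertices of $\calL$ which are within distance $N$ of $x$ and at least $\eta N-1$ apart. Such animals have total weight at most $(2N+1)^2e^{-\tau(\eta N-1)/2}$. Sum over $N$ and remove the box.

In a finite box, the probability of $0\lra n\sfe_1$ is continuous in $u$, and it is at most $e^{-\tau n}$ whenever $f(u)=0$. Hence $f(u_c)=0$. Fix an integer $M\ge1$ with
\begin{equation}\label{eq:M}
c_0M\ge2\tau .
\end{equation}
If $u>u_c$ and $\lambda=\lambda(u_c,u)\le e^{c_0/2}$, then \eqref{eq:lambda}, applied in finite boxes, gives
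\[
G_u(n)\le\lambda^{Mn}e^{-\tau n}+C\sum_{N>Mn}\lambda^Ne^{-c_0N}.
\]
So $f(u)\le M\log\lambda$, which tends to zero as $u\downarrow u_c$. We choose $u_1$ with $f(u_1)\le\tau/2$.

For (c), by (a) and \eqref{eq:M} we may assume that $|\sfC_x|\le Mw$. This leaves polynomially many choices for $y$. If $x$ is farther than $Mw$ from $\calL$, the cluster avoids $\calL$, and \eqref{eq:lambda} bounds the probability by $G_p(x,y)\le e^{-\tau w}$. Otherwise (b), with $\epsilon'=\epsilon/(9M)$, gives
\[
G_u(x,y)\le C_\epsilon\exp\big\{-\tau w+\epsilon w/3+f(u)(1+3MM_{\epsilon'})w\big\}.
\]
It remains to take $u(\epsilon)$ so close to $u_c$ that the last term is at most $\epsilon w/3$.
\end{proof}

\section{Irreducible decomposition of interfaces}\label{sec:Irr}

In this section we cut a long cluster into irreducible pieces. Their sizes have exponential tails, uniformly in $u$ up to and slightly beyond the threshold. This allows us to remove pieces from a cluster (Lemma~\ref{lem:cut}) and to restrict attention to clusters which can be glued together (Lemma~\ref{lem:bridge}).

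\subsection{Break columns and the mass gap}
\emph{Column} $m$ is the set of edges between the hyperplanes $\{x_1=m\}$ and $\{x_1=m+1\}$. Let $\Gamma$ be an animal containing $0$ and $n\sfe_1$, with $n\ge0$. A column $m\in[0,n)$ is a \emph{break column} if it contains exactly one edge of $\Gamma$. Deleting these \emph{break edges} splits $\Gamma$ into animals $\Gamma_0,\dots,\Gamma_k$, ordered from left to right, which we call \emph{pieces}.

Each piece has an \emph{entry} and an \emph{exit}, namely the endpoints of the adjacent break edges. The entry of $\Gamma_0$ is $0$ and the exit of $\Gamma_k$ is $n\sfe_1$. The \emph{width} $w_i$ of $\Gamma_i$ is the horizontal distance from its entry to its exit. Thus
\begin{equation}\label{eq:widths}
w_i+1\le|\Gamma_i|,\qquad\sum_i(w_i+1)=n+1 .
\end{equation}
A piece has \emph{type} $(N,\rho)$ if it has $N$ vertices and lies at distance $\rho$ from $\calL$. It is \emph{pinned} if $\rho=0$. Both $\Gamma_0$ and $\Gamma_k$ are pinned. A \emph{string} is a union of consecutive pieces and of the break edges between them. Its entry, exit and width are defined in the same way.

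Let $I(x,w)$ be the increasing event that $\sfC_x$ has at least two edges in each of the columns $x_1,\dots,x_1+w-1$. If a piece with entry $x$ and width $w$ is open, then $I(x,w)$ occurs.

\begin{proposition}\label{prop:gap}
After decreasing $u_1>u_c$ if necessary, there is $\nu>0$ such that, for all $u\in[p,u_1]$, $x\in\bbG$, $w\ge0$ and $N\ge1$,
\[
\phi_u\big(I(x,w),\ |\sfC_x|\ge N\big)\le Ce^{-\tau w-\nu N}.
\]
\end{proposition}

The proof is given in Section~\ref{sec:gap}.

\subsection{Generating functions}
For $s\ge0$ and a non-negative function $g=g(n,\Gamma)$, put
\[
\langle g\rangle=\sum_{n\ge0}e^{(\tau-s)n}\sum_{\Gamma\ni0,\,n\sfe_1}\phi_u[\Gamma]\,g(n,\Gamma).
\]
Clusters are almost surely finite for $u\leq u_1$, so
\begin{align*}
\chi(u,s)&:=\langle1\rangle=\sum_{n\ge0}e^{-sn}Z_u(n),\\
\psi(u,s)&:=\langle n+1\rangle=\sum_{n\ge0}(n+1)e^{-sn}Z_u(n).
\end{align*}
We have $1\le\chi\le\psi$. Both series converge for $s>f(u)$ and diverge for $s<f(u)$.

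We take the constants $c_0$ and $\nu$ to be valid for both $\phi_u$ and $\phi^\circ$, and fix $\kappa=\min(\nu,c_0)/10$. Apply Lemma~\ref{lem:crude}(b) with $\epsilon=\kappa/2$, and set $s_0=\min(1/2,\epsilon/M_\epsilon)$. For $0\le s\le s_0$ we obtain
\begin{equation}\label{eq:Harnack}
\begin{split}
\sum_{n\ge0}e^{-sn}Z_u(n;r,r')&\le Ce^{\kappa(|r|+|r'|)}\chi,\\
\sum_{n\ge0}(n+1)e^{-sn}Z_u(n;r,r')&\le Ce^{\kappa(|r|+|r'|)}\psi .
\end{split}
\end{equation}
In all that follows, $u\in[p,u_1]$ and $s\in[0,s_0]$.

\begin{lemma}\label{lem:cut}
For a type $t=(N,\rho)$ put $\theta(t)=e^{3\kappa\rho-\nu N/2}$. Let $\#(t_1,\dots,t_j)$ be the number of $i_1<\dots<i_j$ such that $\Gamma_{i_l}$ has type $t_l$ for every $l$. Then:
\begin{enumerate}
\item[(a)] $\langle\#(t_1,\dots,t_j)\rangle\le\chi\prod_{l=1}^j\big(A\chi\,\theta(t_l)\big)$.
\item[(b)] $\langle(n+1)\#(t)\rangle\le C\chi\psi\,\theta(t)$.
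\item[(c)] $\langle\one_{\{|\Gamma_0|=N\}}\rangle\le Ce^{-\nu N/2}\chi$ and $\langle(n+1)\one_{\{|\Gamma_0|=N\}}\rangle\le Ce^{-\nu N/2}\psi$. The same holds for the last piece.
\end{enumerate}
\end{lemma}

\begin{proof}
Mark $j\geq1$ pieces and delete the break edges adjacent to them, of which there are at most $2j$. The animal falls apart into the marked pieces and at most $j+1$ strings. It can be recovered from these parts and from their entries and exits.

Fix all the entries and exits. By Lemma~\ref{lem:weights}(iv) and (ii), and by Proposition~\ref{prop:gap}, the total weight of the corresponding marked animals is at most
\begin{equation}\label{eq:cut}
C^j\prod_{\rm strings}G_u(\text{entry},\text{exit})\prod_{\rm marked\ pieces}e^{-\tau w-\nu N}.
\end{equation}
Now distribute the factor $e^{(\tau-s)n}$ over the strings, the marked pieces and the deleted edges. On each marked piece it cancels $e^{-\tau w}$, and on each deleted edge it is bounded.

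Sum over the widths of the strings. By \eqref{eq:Harnack}, each of the $j+1$ gaps before, between and after the marked pieces contributes at most $Ce^{\kappa(|r|+|r'|)}\chi$, where $r$ and $r'$ are the transversal coordinates of its ends. This also covers a gap with no string, because $\chi\ge1$.

The entry and exit of a piece of type $(N,\rho)$ are within distance $N+\rho$ of $\calL$. Hence there are at most $C(N+\rho)^{2d}$ choices for their transversal coordinates and for the width. Together with the exponential factors from the two adjacent gaps, the piece contributes at most
\[
C(N+\rho)^{2d}e^{2\kappa(N+\rho)-\nu N}\le C\theta(N,\rho).
\]
This remains true with an extra factor $N$ on the left. Claim (a) follows.

For (b), use $n+1\le(m_1+1)+(m_2+1)+N$, where $m_1,m_2$ are the widths of the two strings, and apply both lines of \eqref{eq:Harnack}. For (c), mark the first or the last piece, so that only one gap is present.
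\end{proof}

\subsection{Bridges}
A \emph{bridge} of width $n$ is an animal which contains $0$ and $n\sfe_1$ and lies in $\{0\le x_1\le n\}$. Let $\frB_n$ be the set of such bridges. The exposure of an animal to the line is measured by
\[
V(\Gamma)=\sum_{(x_1,r)\in\Gamma}e^{-c_0|r|}\ \ge\ |\Gamma\cap\calL| .
\]

\begin{lemma}\label{lem:bridge}
{\rm(a)} If $\chi(u,s)<\infty$, then
\[
\sum_ne^{(\tau-s)n}\sum_{\Gamma\in\frB_n}\phi_u[\Gamma]\ge c\chi(u,s).
\]
{\rm(b)} Suppose that $\chi^\circ(0)<\infty$. There is $R_0$ such that, for all $s\in(0,s_0]$,
\[
\sum_n(n+1)e^{(\tau-s)n}\sum_{\Gamma\in\frB_n:\,V(\Gamma)\le R_0}\phi^\circ[\Gamma]\ge c\psi^\circ(s).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cut}(c), if $R$ is a large constant, then at least half of $\chi$ comes from animals whose first and last pieces have at most $R$ vertices. Such an animal lies in $\{-R\le x_1\le n+R\}$. Add to it the segments $[-R,0]$ and $[n,n+R]$ of $\calL$, and translate. The result is a bridge of width $n+2R$. This map changes weights by a bounded factor and has boundedly many preimages, which proves (a).

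A piece of type $(N,\rho)$ contributes at most $Ne^{-c_0\rho}$ to $V$. Since $3\kappa<c_0$, Lemma~\ref{lem:cut}(b) gives
\[
\langle(n+1)V\rangle^\circ\le C\chi^\circ(s)\psi^\circ(s)\le C\psi^\circ(s).
\]
By Markov's inequality and Lemma~\ref{lem:cut}(c), for large $R$ at least half of $\psi^\circ$ comes from animals as above which also satisfy $V\le R$. The same map proves (b), with $R_0=3R$.
\end{proof}

\section{Effective renewal inequalities}\label{sec:Eff}

The next theorem says that $1/\chi$ varies as it would for a renewal sequence whose excursions are those of the reference measure. We use the convention $1/\infty=0$.

\begin{theorem}\label{thm:ABC}
Let $p\le u<u'\le u_1$ and $0\le s\le s_0$.
\begin{enumerate}
\item[(A)] $1/\chi(u',s)\ge1/\chi(u,s)-C(u'-u)$.
\item[(B)] If $\chi(u',s)<\infty$, then $1/\chi(u',s)\le1/\chi(u,s)-c(u'-u)$.
\item[(C)] We have $\chi^\circ(0)<\infty$. Moreover, if $s>f(u)$, then
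\[
\psi(u,s)\asymp\chi(u,s)^2\,\psi^\circ(s).
\]
\end{enumerate}
\end{theorem}

We postpone the proof to Section~\ref{sec:ABC} and first deduce the main results.

\subsection{Proof of Theorem~\ref{thm:FK}}\mbox{}

\step{1} (The reference function). Apply (C) in the geometry (D$_2$) with $u=p$. There $\phi_u=\bulk$, and Theorem~\ref{thm:bulk}(b) gives $\chi\asymp s^{-1/2}$ and $\psi\asymp s^{-3/2}$. Hence $\psi^\circ\asymp s^{-1/2}$ for the homogeneous half-plane, which is also the reference measure of (W). For $d\ge4$, Theorem~\ref{thm:bulk}(b) applies to $\phi^\circ$ directly. Altogether, for $0<s\le s_0$,
\begin{equation}\label{eq:psi0}
\psi^\circ(s)\asymp
\begin{cases}
s^{-1/2}&\text{in (W) and (D$_4$)},\\
\log(1/s)&\text{in (D$_5$)},\\
1&\text{in (D$_d$), } d\ge6.
\end{cases}
\end{equation}

\step{2} (The critical curve). Now consider (W) or (D$_d$) with $d\ge4$, so that $\phi_p=\phi^\circ$. Put $y=1/\chi$ and $s_1=\min(s_0,f(u_1)/2)>0$. For $s\in[0,s_1]$ we have $y(p,s)>0$ and $y(u_1,s)=0$. The function $y(\cdot,s)$ is non-increasing, and it is Lipschitz by (A). Let $u^*(s)\in(p,u_1]$ be its first zero. By (A) and (B),
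\begin{equation}\label{eq:y}
y(u,s)\asymp u^*(s)-u\qquad\text{for } p\le u\le u^*(s).
\end{equation}

Since $Z_u(1)\ge c$, we have $-\partial_s\chi=\langle n\rangle\asymp\psi$. So (C) says that $\partial_sy(u,s)\asymp\psi^\circ(s)$ for $s>f(u)$. Let $0\le s<s'\le s_1$ and $u<u^*(s)$. Then $f(u)\le s$, and integration gives
\[
y(u,s')-y(u,s)\asymp\int_s^{s'}\psi^\circ .
\]
Letting $u\uparrow u^*(s)$ and using \eqref{eq:y}, we find
\begin{equation}\label{eq:curve}
u^*(s')-u^*(s)\asymp\int_s^{s'}\psi^\circ(t)\,dt .
\end{equation}

In particular $u^*$ is continuous and strictly increasing. For $s<s_1$, the series $\chi(u^*(s),s')$ therefore converges if $s'>s$ and diverges if $0\le s'\le s$. This means that $f(u^*(s))=s$. Hence $u_c=u^*(0)>p$, and for small $\delta>0$,
\[
\delta\asymp\int_0^{f(u_c+\delta)}\psi^\circ(t)\,dt .
\]
Together with \eqref{eq:psi0}, this proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:Potts}}
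The map $h\mapsto u$ in \eqref{eq:dual} is a decreasing diffeomorphism. Let $h_w$ and $h_1$ correspond to $u_c$ and to $u^*(s_1/2)$. The statements about $\tau_\beta(h)$ follow from Theorem~\ref{thm:FK} and \eqref{eq:curve}. For the rest, let $p\le u\le u^*(s_1/2)$, and write
\[
f=f(u),\qquad\delta=|u-u_c|\asymp|h-h_w|,\qquad a(n)=e^{-fn}Z_u(n)=e^{\tau(u)n}G_u(n).
\]

\step{1} (Monotonicity in $n$). As $q\geq2$ is an integer, $G_u(n)$ is the two-point function $\mathbb E[\zeta^{\sigma_0}\zeta^{-\sigma_{n\sfe_1}}]$, with $\zeta=e^{2\pi i/q}$, of a ferromagnetic Potts model on $\bbH$ with free boundary conditions. On a strip $\bbZ\times\{0,\dots,H\}$, the symmetrized transfer matrix $T$ in the direction $\sfe_1$ is positive definite, because each $q\times q$ matrix $(e^{J\one_{\{i=j\}}})_{i,j}$ with $J>0$ is. The two-point function on the strip equals $(v,(T/\|T\|)^nv)$, where $v$ is the normalized Perron vector multiplied by $\zeta^{\sigma_0}$. So it is log-convex in $n$, and this persists as $H\to\infty$. Consequently $G_u(n+1)/G_u(n)$ increases to $e^{-\tau(u)}$, and $a(n)$ is non-increasing.

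\step{2} (The partition function). By \eqref{eq:psi0}--\eqref{eq:curve}, $y(u,s)\asymp\delta+\sqrt s$ if $u\le u_c$. If $u\ge u_c$, then $y(u,s)\asymp\sqrt s-\sqrt f$ for $s\geq f$, and $\sqrt f\asymp\delta$. Hence (C) gives, for $0<t\le s_1/2$,
\[
\sum_{m\geq0}(m+1)a(m)e^{-tm}=\psi(u,f+t)\asymp g(t),
\]
where
\[
g(t)=\begin{cases}t^{-1/2}(\delta+\sqrt t)^{-2}&\text{if }u\le u_c,\\ t^{-2}(\delta+\sqrt t)&\text{if }u\ge u_c.\end{cases}
\]
In both cases $\sqrt t\,g(t)$ is non-increasing. For $n\ge2/s_1$, Step 1 gives
\[
n^2a(n)\le2\sum_{m\le n}(m+1)a(m)\le Cg(1/n)\le CK^{-1/2}g(1/(Kn))
\]
for every $K\ge1$. Take $K$ to be a large constant. Then the terms with $m\le n$ make up at most half of the series at $t=1/(Kn)$. The other terms sum to at most $C(Kn)^2a(n)$. So $n^2a(n)\ge cg(1/(Kn))\ge cg(1/n)$, and therefore
\begin{equation}\label{eq:a}
a(n)\asymp n^{-2}g(1/n).
\end{equation}
For bounded $n\ge1$ both sides are of order one. This is the claim about $R_n(h)$.

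\step{3} (Contacts). By FKG,
\[
\calN_n\,Z_u(n)\ge\sum_{m=0}^nZ_u(m)Z_u(n-m)=:(Z_u*Z_u)(n).
\]
For the converse, note that Lemma~\ref{lem:crude}(b), Step 1 and $f\le s_0$ give
\[
Z_u(m;r,r')\le Ce^{\kappa(|r|+|r'|)}Z_u(m).
\]
Also, \eqref{eq:a} gives $Z_u(m)\le C(1+j)^{3/2}Z_u(m+j)$ for all $m,j\geq0$. Use \eqref{eq:cut} with one marked pinned piece and with $n$ fixed. The widths of the two strings add up to $n-j$ for some $j\le N+1$, where an absent string counts as having width zero. Summing as in Lemma~\ref{lem:cut},
\[
\calN_n\,Z_u(n)\le C\sum_NNe^{-\nu N/2}\max_{0\le j\le\min(N+1,n)}(Z_u*Z_u)(n-j)\le C(Z_u*Z_u)(n).
\]
Thus $\calN_n\asymp(a*a)(n)/a(n)\asymp\sum_{m\le n/2}a(m)$. By \eqref{eq:a}, this is of order $\Delta^{-1}$ if $u\le u_c$, and of order $n\Delta$ if $u\ge u_c$.\qed

\section{Proof of Theorem~\ref{thm:ABC}}\label{sec:ABC}

Claim (A) and the upper bound in (C) come from cutting. Claim (B) and the lower bound in (C) come from gluing bridges.

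\subsection{Claim (A)}
This is where we use the expansion of \cite{IST}. By subdividing $[u,u']$ we may assume that $\lambda=\lambda(u,u')\le e^{\nu/4}$. Write $\chi=\chi(u,s)$. By \eqref{eq:lambda},
\[
\chi(u',s)\le\Big\langle\prod_{i:\,\Gamma_i\text{ pinned}}\big(1+(\lambda^{|\Gamma_i|}-1)\big)\Big\rangle ,
\]
where the bracket is computed at $u$. Expand the product and apply Lemma~\ref{lem:cut}(a). Since $\sum_N(\lambda^N-1)e^{-\nu N/2}\le C(u'-u)$, we obtain
\[
\chi(u',s)\le\chi\sum_{j\ge0}\big(C(u'-u)\chi\big)^j .
\]
If $C(u'-u)\chi<1$, this is (A). Otherwise the right-hand side of (A) is non-positive.\qed

\subsection{Claim (B)}
Let $E=\{0\lra n\sfe_1\}$, and let $\phi$ be the version of $\phi_u$ in a finite box. Then
\[
\frac{d}{du}\phi(E)=\frac1{u(1-u)}\sum_{e\subset\calL}{\rm Cov}(\omega_e,\one_E).
\]
The law of the other edges given $\omega_e=1$ dominates their law given $\omega_e=0$. Therefore
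\[
{\rm Cov}(\omega_e,\one_E)\ge\phi(\omega_e=0)\,\phi(e\text{ is open and pivotal for }E),
\]
and $\phi(\omega_e=0)\ge1-u$. Let $P(n,\Gamma)$ be the number of break edges of $\Gamma$ on $\calL$. All of them are pivotal. Integrating in $u$, removing the box by Fatou's lemma and summing over $n$, we get
\[
\chi(u',s)-\chi(u,s)\ge\int_u^{u'}\langle P\rangle_v\,dv,
\]
where the subscript indicates the parameter on $\calL$.

Two bridges, placed one after the other and joined by an edge of $\calL$, form an animal with a marked break edge on $\calL$. The marked animal determines the two bridges. By Lemma~\ref{lem:weights}(i) and (iv), its weight is at least a constant times the product of theirs. So Lemma~\ref{lem:bridge}(a) gives $\langle P\rangle_v\ge c\chi(v,s)^2$. It follows that
\[
\frac1{\chi(u,s)}-\frac1{\chi(u',s)}\ge c(u'-u)\frac{\chi(u,s)}{\chi(u',s)} .
\]
By (A), $\chi(\cdot,s)$ is continuous on $[u,u']$. Apply the last inequality on the intervals of a fine partition of $[u,u']$ and add up.\qed

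\subsection{Claim (C)}\mbox{}

\step{1} (The reference measure is strictly delocalized). For $d\ge4$, $\chi^\circ(0)<\infty$ follows from Theorem~\ref{thm:bulk}(b). For the half-plane we use the series and parallel laws. In terms of the odds $v=p/(1-p)$, two edges in parallel act on connections as one edge with $1+v=(1+v_1)(1+v_2)$. Two edges in series act as one edge with $v=v_1v_2/(v_1+v_2+q)$.

Start from $\bulk$ on $\bbZ^2$. Below $\calL$, keep only the horizontal edges at height $-1$ and the vertical edges between heights $-1$ and $0$. Replace each of these vertical edges by two equal parallel edges, without changing connection probabilities. Then split each vertex at height $-1$ into a left and a right copy, each keeping one vertical and one horizontal edge. Deleting edges and splitting vertices can only decrease connection probabilities.

Every edge of $\calL$ now has its own bypass of length three. So the resulting model is equivalent to (W) with some $u_0>p$. Hence $G_{u_0}(n)\le e^{-\tau n}$ in (W), and $f(u_0)=0$. Claim (B) in that geometry gives $1/\chi^\circ(s)\ge c(u_0-p)$ for all $s\in(0,s_0]$. Let $s\downarrow0$.

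\step{2} (Upper bound). By \eqref{eq:widths}, $\psi=\langle\sum_i(w_i+1)\rangle$. By Lemma~\ref{lem:cut}(a), the pinned pieces contribute at most
\[
C\chi^2\sum_NNe^{-\nu N/2}\le C\chi^2\psi^\circ .
\]

The other pieces are grouped into maximal strings which avoid $\calL$. Such a string $X$ contributes its width plus one, and it is flanked by two pinned pieces. Mark these two pieces and repeat the proof of \eqref{eq:cut}, this time taking $D=X$ in Lemma~\ref{lem:weights}(ii). The factor $G_u$ of the middle string is then replaced by
\[
\sum_X\phi_u[X]\le\sum_X\phi^\circ[X]\le G^\circ(\text{entry},\text{exit}).
\]
In (D$_2$), we first reflect $X$ if it lies below $\calL$. Now sum over the width of $X$ using the second line of \eqref{eq:Harnack} for $\phi^\circ$, and sum over everything else as in Lemma~\ref{lem:cut}. The result is at most $C\chi^2\psi^\circ$.

\step{3} (The cost of running near the line). We claim that, for every animal $\Gamma$ in the graph of $\phi^\circ$,
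\begin{equation}\label{eq:compare}
\phi_u[\Gamma]\ge e^{-CV(\Gamma)}\phi^\circ[\Gamma].
\end{equation}
By \eqref{eq:weight} it suffices to compare the probabilities that $\bar\Gamma$ is closed. We close its edges one at a time. Let $F$ be the set of edges closed before $e$, and let $\phi_u^F$ and $\phi^{\circ F}$ be the free measures with the parameters on $F$ set to zero. Under both, $e$ is closed with probability at least $1-\bar u$.

Suppose that $e$ is at distance $\rho\ge1$ from $\calL$. Apply Lemma~\ref{lem:weights}(iii) to the animals which contain $e$ and avoid $\calL$, and Lemma~\ref{lem:crude}(a) to the others. This gives
\[
\phi_u^F(e\text{ is open})\le\phi^{\circ F}(e\text{ is open})+Ce^{-c_0\rho}.
\]
Consequently,
\[
\phi_u^F(e\text{ is closed})\ge\exp(-Ce^{-c_0\rho})\,\phi^{\circ F}(e\text{ is closed}).
\]
This inequality also holds for $\rho=0$, by the lower bound $1-\bar u$. Taking the product over $e\in\bar\Gamma$ proves \eqref{eq:compare}.

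\step{4} (Lower bound). Take three bridges $B_1,B_2,B_3$, where $B_2$ lies in the graph of $\phi^\circ$ and $V(B_2)\le R_0$. Place them one after the other and join them by two edges of $\calL$, to obtain a bridge $\Gamma$ of width $n$. By Lemma~\ref{lem:weights}(i) and (iv), and by \eqref{eq:compare},
\[
\phi_u[\Gamma]\ge c\,\phi_u[B_1]\,\phi^\circ[B_2]\,\phi_u[B_3].
\]

Mark one of the hyperplanes $\{x_1=m\}$ which meet $B_2$. If $B_2$ has width $n_2$, there are $n_2+1$ of them. A given pair $(\Gamma,m)$ arises from at most $R_0^2$ triples. Indeed, $B_2$ has at most $R_0$ vertices on $\calL$. So its left end is one of the last $R_0$ vertices of $\Gamma\cap\calL$ with $x_1\le m$, and its right end is one of the first $R_0$ with $x_1\ge m$. There are at most $n+1$ values of $m$ for each $\Gamma$. Summing over marked triples, with Lemma~\ref{lem:bridge}(a) for $B_1,B_3$ and Lemma~\ref{lem:bridge}(b) for $B_2$, we get $R_0^2\,\psi\ge c\chi^2\psi^\circ$.\qed

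\section{Proof of Proposition~\ref{prop:gap}}\label{sec:gap}

Let $M$ be as in \eqref{eq:M}. It suffices to show that, for large $w$,
\begin{equation}\label{eq:target}
\phi_u\big(I(x,w),\ |\sfC_x|\le Mw\big)\le Ce^{-(\tau+c)w}.
\end{equation}
Indeed, \eqref{eq:target} and Lemma~\ref{lem:crude}(a) give $\phi_u(I(x,w))\le Ce^{-(\tau+c')w}$, which is the claim for $N\le Mw$. For $N>Mw$ we have $e^{-c_0N}\le e^{-\tau w-c_0N/2}$.

Assume that $x_1=0$, and let $\Gamma$ be a value of $\sfC_x$ on the event in \eqref{eq:target}. Let $\ell$ be a large integer, to be fixed in Step 1, and let $K=16M\ell$ and $w\ge16\ell$. Call a column $m\in[0,w)$ \emph{narrow} if any two edges of $\Gamma$ in it are within distance $K$ of each other. If few columns are narrow, the animal contains many long disjoint branches. If many are narrow, there are many ways to create break columns.

\step{1} (Fewer than $w/(16\ell)$ narrow columns). The animal has at most $Mw$ edges parallel to $\sfe_1$. So there is a residue class modulo $2\ell$ whose columns in $[0,w)$ contain at most $J=\lfloor Mw/(2\ell)\rfloor$ edges of $\Gamma$. Let $T$ be the set of these edges, and delete them. Consecutive columns of the class delimit $k\ge w/(2\ell)-2$ slabs, each made of $2\ell$ hyperplanes.

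Since $\Gamma$ joins $\{x_1=0\}$ to $\{x_1=w\}$, each slab contains a component of $\Gamma\setminus T$ that crosses it. This component contains an endpoint of an edge of $T$ and reaches horizontal distance $2\ell-1$ from that endpoint. Choose one such component in each slab and mark the endpoint as \emph{long}.

At most $w/(16\ell)$ slabs contain more than $K$ vertices of $\Gamma$, and fewer than $w/(16\ell)$ slabs have a narrow middle column. At least $w/(4\ell)$ slabs remain. In each of these, the middle column has two edges at distance more than $K$. They lie in different components, so one of them lies outside the chosen crossing component. Because $\Gamma$ is connected, the component of that edge contains an endpoint of an edge of $T$, and it reaches horizontal distance $\ell$ from that endpoint. Mark this endpoint as \emph{short}.

Fix $T$ and the marks. Then $\phi_u[\Gamma]\le A^J\phi_u[\Gamma\setminus T]$. The graph $\Gamma\setminus T$ is the union of the clusters of the endpoints of $T$, so different animals $\Gamma$ give disjoint events. On each of these events, the marked vertices lie in distinct clusters with the horizontal extents just described. Apply Lemma~\ref{lem:weights}(ii), and Lemma~\ref{lem:crude}(c) with $\epsilon=\tau/20$. For large $\ell$, the total weight is at most
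\begin{equation}\label{eq:slabs}
A^J\big(Ce^{-(\tau-\epsilon)(2\ell-1)}\big)^k\big(Ce^{-(\tau-\epsilon)\ell}\big)^{w/(4\ell)},
\end{equation}
where $A$ and $C$ do not depend on $\ell$.

It remains to count the sets $T$. A walk around a spanning tree of $\Gamma$, started at $x$, visits all the left endpoints of $T$ in at most $2Mw$ steps. So $T$ is encoded by $J$ vectors of $\bbZ^d$ with total length at most $2Mw$. Including the residue class and the marks, the number of choices is at most
\[
2\ell\cdot3^{2J}\,2^{dJ}\binom{2Mw+dJ}{dJ}\le2\ell\exp\Big(Cw\frac{\log\ell}\ell\Big).
\]
Multiplying by \eqref{eq:slabs}, we get at most
\[
C_\ell\exp\Big(-\frac54(\tau-\epsilon)w+Cw\frac{\log\ell}\ell\Big).
\]
Since $\frac54\cdot\frac{19}{20}>\frac{11}{10}$, this is at most $C_\ell e^{-11\tau w/10}$ once $\ell$ is large. We fix such an $\ell$, and with it $K$.

\step{2} (At least $n_0=\lceil w/(16\ell)\rceil$ narrow columns). Let $S$ be a set of $j$ narrow columns of $\Gamma$. For $m\in S$, let $Q_m\subset\bbZ^{d-1}$ be the smallest box containing the transversal coordinates of the edges of $\Gamma$ in column $m$. Its sides are at most $K$. Add to $\Gamma$ all the vertices and edges of $\{m\}\times Q_m$ and of $\{m+1\}\times Q_m$, and delete all its edges in column $m$ except the first in some fixed order. Doing this for every $m\in S$ produces an animal $\Gamma_S\subset\bbG$ which contains $x$ and reaches $\{x_1=w\}$. By finite energy, $\phi_u[\Gamma]\le A_1^j\phi_u[\Gamma_S]$ for a constant $A_1\geq1$.

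No column outside $S$ has been changed, and $\Gamma$ had at least two edges in every column of $[0,w)$. So $S$ is exactly the set of columns in $[0,w)$ where $\Gamma_S$ has a single edge. Moreover, $\Gamma$ and $\Gamma_S$ differ only within bounded distance of these $j$ edges. After increasing $A_1$, each animal therefore has at most $A_1^j$ preimages $(\Gamma,S)$.

Let $W$ be the total weight of the animals $\Gamma$ considered in this step. By Lemma~\ref{lem:crude}(c), for every $\epsilon>0$ and $u\le u(\epsilon)$,
\[
\binom{n_0}jW\le A_1^{2j}\,C_\epsilon e^{-(\tau-\epsilon)w}.
\]
Take $j=\lfloor n_0/(eA_1^2)\rfloor$, so that $\binom{n_0}j\ge(eA_1^2)^j$. With $c_1=1/(16e\ell A_1^2)$ we obtain
\[
W\le C_\epsilon e^{-(\tau+c_1-\epsilon)w}.
\]
The constant $c_1$ does not depend on $\epsilon$. Choose $\epsilon=c_1/2$, and decrease $u_1$ to $\min\{u_1,u(c_1/2),u(\tau/20)\}>u_c$. The two steps together give \eqref{eq:target}.\qed

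\end{document}
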